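\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\av}{\sideset{}{^{*}}\sum}

\title{Picard-Maximal Fibres in One-Parameter Families of Surfaces}
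\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $g:X\to S$ be a smooth projective family of surfaces over a curve. We study the fibres whose Picard rank attains the Lefschetz bound $h^{1,1}$. Over a number field, we bound the discriminant of such a fibre in terms of its height and degree. If the variable cohomology has full orthogonal monodromy and satisfies $h^{1,1}\geq h^{2,0}+2$, we prove a logarithmic Galois-orbit height bound and deduce that these fibres are finite in number. The family need not degenerate, and its geometric genus is arbitrary. One consequence is the following statement of Andr\'e-Oort type, which in degree at least $5$ lies outside the setting of Shimura varieties:
\begin{quote}
Every Lefschetz pencil of surfaces of degree at least $4$ in $\mathbb{P}^3_{\C}$ has only finitely many smooth members of maximal Picard rank.
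\end{quote}
The proof combines a ramification bound obtained from a tower of \'etale covers, an integral estimate for the Sen operator, and new relations on $G$-functions that hold uniformly at all places.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

\subsubsection{Picard Jumps and Galois Orbits}

A cohomology class on a surface of geometric genus $p_g$ must satisfy $p_g$ equations in order to be algebraic. When $p_g\geq2$, the Hodge-theoretic Zilber-Pink conjecture \cite{BKU} therefore predicts that the Picard rank jumps only finitely often in a one-parameter family with large monodromy. The most special fibres are those of Picard rank $h^{1,1}$, studied for instance in \cite{Persson,Beauville}. They are the analogues of singular moduli and of singular K3 surfaces, and their finiteness is the analogue of the Andr\'e-Oort conjecture for curves.

The Pila-Zannier strategy \cite{PZ} reduces such a statement to showing that the discriminant of the Picard lattice of a special fibre $X_s$ is polynomially bounded by the degree of $s$. This is usually done in two steps. One bounds the height of $s$ by its degree, and one bounds the discriminant by the height and the degree.

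\subsubsection{Two Obstacles}

Urbanik \cite{Urbanik} carries out the first step for sufficiently large Picard jumps, provided the family has a degeneration with infinite local monodromy. This excludes Lefschetz pencils of surfaces, whose local monodromies are reflections. His second step uses the Kuga-Satake construction and the estimates of Masser and W\"ustholz, so his finiteness theorem is confined to K3 surfaces. When $p_g\geq 2$ there is in general no abelian variety to which those estimates could be applied. In this paper we remove both obstacles for fibres of maximal Picard rank.

\subsection{Results}

Let $g:X\to S$ be a smooth projective family of connected surfaces over a smooth geometrically connected curve, defined over a subfield $K\subset\C$. Its \emph{variable part} $\V\subset R^2g_*\Z(1)/\mathrm{torsion}$ is the orthogonal complement of the classes with finite monodromy orbit. We write
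\[ a=h^{2,0}(\V),\qquad b=h^{1,1}(\V),\qquad n=2a+b, \]
ignoring the Tate twist when indexing Hodge numbers. Let $\Lambda_s\subset\V_s$ be the lattice of Hodge classes. These are divisor classes, by the Lefschetz theorem.

We call $s$ \emph{maximal} if $\Lambda_s$ has rank $b$. This holds whenever $X_s$ has Picard rank $h^{1,1}(X_s)$. We say that $g$ has \emph{full monodromy} if the Zariski closure of the monodromy group of $\V$ contains the special orthogonal group.

In the first two theorems $K$ is a number field, $\theta\geq1$ is a logarithmic Weil height for an ample divisor on the smooth completion $\overline S$, and $d(s)=[K(s):\Q]$.

\begin{thm}\label{discthm}
Suppose $b\geq1$. There is a constant $c$ such that every maximal $s\in S(\Qb)$ satisfies
\[ \log|\disc\Lambda_s|\leq c\,(\theta(s)+\log d(s)). \]
\end{thm}

\begin{thm}\label{heightthm}
Suppose that $g$ has full monodromy, $a\geq1$ and $b\geq a+2$. There is a constant $c$ such that every maximal $s\in S(\Qb)$ satisfies
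\[ \theta(s)\leq c\,(1+\log d(s)). \]
\end{thm}

The first bound is exponential in the height, so it is essential that the second is logarithmic in the degree. Together they give our main result.

\begin{thm}\label{mainthm}
Let $g:X\to S$ be a smooth projective family of surfaces over a complex curve, with full monodromy, $a\geq1$ and $b\geq a+2$. Then $S(\C)$ contains only finitely many maximal points. In particular, only finitely many fibres have Picard rank $h^{1,1}$.
\end{thm}

\begin{cor}
A Lefschetz pencil of surfaces of degree $\delta\geq4$ in $\mathbb{P}^3_\C$ has only finitely many smooth members of maximal Picard rank. The same holds for every Lefschetz pencil in $|\delta H|$ on a smooth complex projective threefold, for $H$ ample and $\delta$ sufficiently large.
\end{cor}

\begin{proof}
The monodromy on the vanishing cohomology is absolutely irreducible, and is either finite or Zariski dense in the orthogonal group \cite[\S4.4]{WeilII}. If it is finite, only one Hodge type occurs. So once the vanishing cohomology has $h^{2,0}\geq1$, it equals $\V_\Q$ and the monodromy is full.

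In $\mathbb{P}^3$ we have $a=\binom{\delta-1}{3}$ and $b=(2\delta^3-6\delta^2+7\delta)/3-1\geq a+2$. On an arbitrary threefold, $a\sim\delta^3H^3/6$ and $b\sim2\delta^3H^3/3$.
\end{proof}

\begin{rem}
Some condition on $(a,b)$ is necessary. The squares of the members of a non-isotrivial family of elliptic curves have $a=b=1$ and infinitely many maximal fibres.
\end{rem}

\begin{rem}
We do not prove the full Zilber-Pink prediction, which concerns all jumps of the Picard rank. Maximality is used in an essential way in Lemma \ref{senlem} and Lemma \ref{rellem}. The proof of Theorem \ref{mainthm} is also ineffective.
\end{rem}

\subsection{Techniques}

At a maximal point, $\Lambda_s$ and its orthogonal complement have no Hodge-Tate weight in common. A prime $p$ dividing $\disc\Lambda_s$ produces, with finitely many exceptions, a congruence between the two Galois representations. This can only happen if every place of $K(s)$ above $p$ is ramified or of bad reduction, and Sen theory makes this quantitative. On the other hand, a divisor class lifts $s$ to every level of a tower of \'etale covers of $S$, with bounded increase in degree. We use these lifts to bound the ramification of $K(s)$. This proves Theorem \ref{discthm}.

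For Theorem \ref{heightthm} we expand around one of the maximal points $s_0$. Suppose that another maximal point $s$ is $p$-adically close to $s_0$, with local parameter $t$. Transport the divisor classes of $X_{s_0}$ to $s$ and project them away from $\Lambda_s$. The cup product then gives a quadratic form on $\Lambda_{s_0}$ \emph{with coefficients in $\Q_p$}. This form vanishes on the subspace $U(t)$ of classes that remain in $F^1$, and hence on the Galois conjugates of $U(t)$. A conjugate is described by a single new parameter $w$. Since $\dim U(t)=b-a\geq2$, there are enough equations to eliminate $w$. If instead $U(t)$ is defined over $\Q_p$, then $p$-adic Hodge theory gives a different relation. In both cases the resulting equations do not depend on $p$.

\subsection{Relation to Other Work}

The $G$-function method is due to Bombieri \cite{Bombieri} and Andr\'e \cite{AndreG}. Daw and Orr applied it to unlikely intersections, with relations at all finite places in \cite{DO}. Our starting point is \cite{Urbanik}. Interior centres go back to Andr\'e and Beukers, and were used for Zilber-Pink problems by Daw, Orr and Papas \cite{DOP}.

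Degeneration hypotheses were removed for curves in $\mathcal A_2$ by OpenAI \cite{OAI1}, and for curves in $Y(1)^3$ by Papas \cite{Papas}. From this line of work we borrow two ideas: to centre at one of the special points, and to compare a point with its conjugate under a local Galois element. In \cite{Papas} the places are sorted according to that element, which costs a power of the degree. Here the conjugate is eliminated, which is what makes a logarithmic bound possible.

OpenAI has since announced the Zilber-Pink conjecture for mixed Shimura varieties \cite{OAI2}. For $a=1$, Theorem \ref{mainthm} is a known case of the Andr\'e-Oort conjecture, although our proof uses no lower bound for class numbers. For $a\geq2$ and $b\geq a+2$ the group $\SO(2a,b)$ is not of Hermitian type, so $\V$ does not come from a Shimura variety. In that range, finiteness for points of \emph{bounded degree} follows from Cadoret and Tamagawa \cite{CT}. The content of Theorem \ref{mainthm} is that the degree is unrestricted.

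Proposition \ref{ramprop} is in the spirit of the algebraization theorems of the Chudnovskys, Andr\'e and Bost (see \cite{Bost}). Its proof counts leading coefficients in the manner of Perelli and Zannier.

\subsection{Conventions}

We put $\Q_\infty=\mathbb{R}$ and $\Qb_\infty=\C$. For a number field $L$, the letter $\iota$ denotes an embedding $L\to\Qb_p$ with $p\leq\infty$. We write $\sum^*_\iota$ for the sum over all $p$ and $\iota$, divided by $[L:\Q]$. Thus $\hgt(\xi)=\sum^*_\iota\log^+|\iota\xi|$ is the Weil height, and the product formula reads $\sum^*_\iota\log|\iota\xi|=0$. Implied constants never depend on the varying point $s$.

Our statements are unaffected by enlarging $K$, shrinking $S$, or passing to a finite cover of $S$. We therefore assume that $S$ is affine and that the geometric monodromy on $H^2/\mathrm{torsion}$ is trivial modulo $3$. Then the local monodromies are unipotent, the $3$-adic geometric monodromy group is pro-$3$, and the classes with finite orbit are invariant.

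The invariant classes are those coming from a smooth compactification of $X$ \cite{HodgeII}. So $\V$ has \'etale realizations and a de Rham realization $(\mathcal V,\nabla)$ over $K$, and Galois conjugates of maximal points are maximal. The cup product $\langle\cdot,\cdot\rangle$ is non-degenerate on $\V_\Q$ and negative definite on $\Lambda_s$.

For $s$ maximal, $e_s$ denotes the orthogonal projector with kernel spanned by $\Lambda_s$, in any realization. We let $m(s)$ be the least positive integer with $m(s)e_s\in\End(\V_s)$. The index of $\Lambda_s\oplus\Lambda_s^\perp$ in $\V_s$ is at most $m(s)^n$, so
\begin{equation}\label{discm}
|\disc\Lambda_s|\ll m(s)^{2n}.
\end{equation}

\section{The Arithmetic of Maximal Fibres}

In this section $K$ is a number field. Fix a non-constant $x\in K(S)$. After enlarging $K$, choose a multiple $N$ of $6\disc K$ such that the following hold over $\cO_K[1/N]$:
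\begin{itemize}
\item[-] $\overline S$ has a smooth projective model $\overline{\mathcal S}$, and $x$ extends to a morphism $\overline{\mathcal S}\to\mathbb{P}^1$;
\item[-] the points of $\overline S\setminus S$ extend to disjoint sections, with complement $\mathcal S$; and
\item[-] $g$ extends to a smooth projective family over $\mathcal S$.
\end{itemize}
With $\mathfrak d$ the different of $K(s)/\Q$, set
\[ \delta_\iota(s)=-\log|\iota\mathfrak d|,\qquad \Delta(s)=\av_{\iota,\ p\nmid N\infty}\delta_\iota(s). \]

\subsection{Ramification Bounds}

For an arbitrary algebraic point one only has $\Delta(s)\ll d(s)\theta(s)$. A Picard jump forces a much better bound.

\begin{prop}\label{ramprop}
If $s\in S(\Qb)$ and $\Lambda_s\neq0$, then $\Delta(s)\ll\theta(s)+\log d(s)$.
\end{prop}

We use the following elementary count.

\begin{lem}\label{countlem}
Let $R_\iota>0$ be real numbers, almost all equal to $1$, and put $\log R=\sum^*_\iota\log R_\iota$. At most $(2R+1)^{[L:\Q]}$ elements $\xi\in L$ satisfy $|\iota\xi|\leq R_\iota$ for all $\iota$.
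\end{lem}

\begin{proof}
The conditions at the finite places define a fractional ideal $\mathfrak a$. Put $M=\lfloor2R\rfloor+1$. Two solutions that are congruent modulo $M\mathfrak a$ are equal, by the product formula.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ramprop}]
We discard finitely many $s$, so that $x$ is a finite \'etale map from an open subset of $S$ onto a neighbourhood of $x(s)$ in $\mathbb{A}^1$. Write $\theta=\theta(s)$ and $d=d(s)$.

\paragraph{The Cover:} Choose a primitive $\lambda\in\Lambda_s$ and an integer $k\geq1$. The pair $(s,\lambda)$ defines a closed point $c$ of the finite \'etale $S$-scheme $\V/3^k\V$. Let $C$ be the connected component of this $K$-scheme containing $c$. Put $L=K(c)$ and $\mu=[K(C):K(x)]$. The Galois group of $K(s)$ acts on $\Lambda_s$ through a finite group of bounded order, so $[L:\Q]\ll d$, uniformly in $k$.

Fix generators of the monodromy group. They have no common fixed vector. So there is a constant $k_0$ such that for every primitive $\lambda$, some generator $\gamma$ satisfies $(\gamma-1)\lambda\not\equiv0\bmod 3^{k_0}$. As $\gamma\equiv1\bmod3$, the operator $\gamma^{3^j}-1$ is the product of $3^j(\gamma-1)$ with a $3$-adically invertible operator. Hence
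\begin{equation}\label{mubound}
\mu\geq3^{k-k_0}.
\end{equation}

For $P\in K(C)$ vanishing to order at least $j$ at $c$, let $c_j(P)\in L$ be the coefficient of $(x-x(s))^j$ in its expansion. Assume that, for some integer $D$,
\begin{equation}\label{Pbound}
\begin{gathered}
P\text{ is integral over }\Z[x],\qquad P/x^{2D}\text{ is integral over }\Z[1/x],\\
|P|\leq4^D\max(1,|x|)^{2D}\text{ at all complex points.}
\end{gathered}
\end{equation}
We estimate $c_j(P)$ at each place.

\paragraph{Good Places:} Let $p\nmid N\infty$. We claim that the normalization of $\overline{\mathcal S}$ in $C$ is \'etale over $\overline{\mathcal S}$ at the reduction of $\iota c$. If $\iota s$ reduces into $\mathcal S$, this follows from smooth proper base change.

Otherwise let $y$ be a local equation of the boundary, and put $W=W(\overline{\mathbb F}_p)$. By Abhyankar's lemma the fundamental group of $W[[y]][1/y]$ is $\prod_{\ell\neq p}\Z_\ell(1)$. It acts on $\V\otimes\Z_3$ through the unipotent local monodromy. The inertia group at $\iota s$ has open image in it, and an open subgroup of inertia fixes the divisor class $\lambda$. By unipotence the whole group fixes $\lambda$. This proves the claim.

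The completed strict local ring at the reduction of $\iota c$ is thus $W[[y]]$, with $y$ a local parameter on $\overline{\mathcal S}$. The value $y_0=y(\iota s)$ generates $W[1/p]\,\iota(L)$ over $W[1/p]$. Its minimal polynomial $f$ therefore satisfies $\log|f'(y_0)|\leq-\delta_\iota(s)$. According as $|\iota x(s)|\leq1$ or not, $P$ or $P/x^{2D}$ lies in $W[[y]]$, where it is divisible by $f^j$. We obtain
\[ \log|\iota c_j(P)|\leq2D\log^+|\iota x(s)|+j\log^+\Big|\frac{dy}{dx}(\iota s)\Big|-j\,\delta_\iota(s). \]
The terms $\log^+|dy/dx|$ are bounded by local heights for a fixed divisor, so their normalized sum is $O(\theta)$.

\paragraph{Remaining Places:} Let $p\mid N\infty$. Apply the implicit function theorem to a fixed plane equation for $S$. The local inverse of $x$ at $\iota s$ is then defined, with values in $S$, on a closed disc of radius $r_\iota\leq1$, where $\sum^*_{p\mid N\infty}\log r_\iota^{-1}\ll\theta$. If $p=\infty$, this inverse lifts to $C$.

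Suppose $p<\infty$. Geometrically, $C\to S$ is split by a tower of at most $n^2k$ cyclic covers of degree $3$. A cyclic cubic cover of a closed disc over $\C_p$ is given by a cube root of $1+\phi$, where $|\phi|<1$ and $\phi$ vanishes at the centre. It splits once the radius is multiplied by $|9|_p$. So the inverse of $x$ lifts through $\iota c$ on the disc of radius $r_\iota|9|_p^{n^2k}$. In both cases we apply Cauchy's estimate on the lifted disc.

Altogether we obtain bounds $|\iota c_j(P)|\leq R_{j,\iota}$, independent of $P$, with
\begin{equation}\label{Rbound}
\av_\iota\log R_{j,\iota}\leq C_1D\theta+j\big(C_1(\theta+k)-\Delta(s)\big).
\end{equation}
Here $C_1$ is independent of $s$, $k$, $D$ and $j$.

\paragraph{Counting:} Choose a generator $\eta$ of $K(C)/K(x)$ that is integral over $\Z[x]$. Consider the $2^{D^2\mu}$ distinct functions
\[ \sum_{0\leq i<D}\ \sum_{0\leq l<\mu}\epsilon_{il}\,x^i\eta^l,\qquad \epsilon_{il}\in\{0,1,\dots,2^D-1\}. \]
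For $D$ large in terms of $\eta$, all their differences satisfy (\ref{Pbound}).

Suppose that $\Delta(s)\geq2C_1(\theta+k)$. Then (\ref{Rbound}) is at most $C_1\theta(D-j)$. By the product formula, no non-zero difference vanishes at $c$ to order greater than $D$. For $j\leq D$, once the expansion of one of our functions is fixed below order $j$, Lemma \ref{countlem} leaves at most $(3e^{C_1D\theta})^{[L:\Q]}$ choices for the next coefficient. Hence
\[ D^2\mu\log2\leq(D+1)\,[L:\Q]\,(C_1D\theta+\log3). \]
Letting $D\to\infty$ gives $\mu\leq C_2d\theta$, with $C_2$ independent of $s$ and $k$.

Now take $k$ minimal with $3^{k-k_0}>C_2d\theta$. The last inequality then contradicts (\ref{mubound}). So $\Delta(s)<2C_1(\theta+k)\ll\theta+\log d$.
\end{proof}

\subsection{Hodge-Tate Projectors}

\begin{lem}\label{senlem}
Let $E/\Q_p$ be finite, and put $\delta=v_p(\mathfrak d_{E/\Q_p})$. Let $M$ be a Galois-stable lattice in an $n$-dimensional Hodge-Tate representation $V_0\oplus V_1$ of $G_E$. Assume that $V_0$ has only the weight $0$ and that $V_1$ has only the weights $\pm1$. Let $e$ be the projector onto $V_1$.
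\begin{itemize}
\item[(1)] We have $p^ke\in\End(M)$ for some $k\leq C(n)(1+\delta)$.
\item[(2)] If $\delta=0$, $p\geq5$ and the representation is crystalline, then $e\in\End(M)$.
\end{itemize}
\end{lem}

\begin{proof}
For (2), the module $M/((M\cap V_0)\oplus(M\cap V_1))$ is a quotient of a lattice in $V_0$ and also of a lattice in $V_1$. The weights lie in an interval of length $2\leq p-2$. In this range the Fontaine-Laffaille functor is exact and fully faithful, its essential image is stable under subquotients, and morphisms are strict \cite{FL}. A non-zero common quotient would thus give a common weight. So the module vanishes.

For (1), we have $e=\Theta^2$ on $M\otimes\C_p$, where $\Theta$ is the Sen operator. We bound $\Theta$ by making the constants in the Tate-Sen method explicit. Let $E'$ be the splitting field of $M/p^8M$, and let $\delta'$ be the valuation of its absolute different. Then $\delta'\leq\delta+1+v_p([E':E])\leq\delta+1+9n^2$.

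Let $G^u$ be the upper ramification filtration of $G_{\Q_p}$. For a finite extension $B/\Q_p$, write $B^u$ for the subfield fixed by $G^u$. The conductor-discriminant formula gives
\begin{equation}\label{diffint}
v_p(\mathfrak d_{B/\Q_p})=\int_{-1}^\infty\big(1-[B:B^u]^{-1}\big)\,du.
\end{equation}
It follows that $G^u$ fixes $E'$ for $u>2\delta'-1$. Put $r=\lceil2\delta'\rceil+2$, $F_j=\Q_p(\mu_{p^j})$ and $E_j=E'F_j$.

For $r-1<u\leq r$, the group $G^u$ fixes $E_r$ but not $F_{r+1}$. So $E_r\cap F_\infty=F_r$. By (\ref{diffint}) the different of $E_r$ has valuation at most $r$, while that of $F_r$ has valuation $r-1/(p-1)$. Thus $\mathfrak d_{E_r/F_r}$ divides $p$, and
\begin{equation}\label{sandwich}
p\,\cO_{E_\infty}\subset\cO_{E_r}\otimes_{\cO_{F_r}}\cO_{F_\infty}\subset\cO_{E_\infty}.
\end{equation}

Let $\gamma$ generate $\Gal(E_\infty/E_r)$. We have $\cO_{F_\infty}=\cO_{F_r}\oplus\bigoplus_{j>r}X_j$, where $X_j$ is spanned over $\cO_{F_r}$ by the primitive $p^j$-th roots of unity. The element $\gamma^{p^{j-r-1}}$ multiplies each of these by a primitive $p$-th root of unity. Hence $(\gamma-1)X_j\supset pX_j$.

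By (\ref{sandwich}), the normalized trace $\widehat E_\infty\to E_r$ lowers valuations by at most $c_2=1$. On its kernel, $(\gamma-1)^{-1}$ lowers them by at most $c_3=2$. The remaining Tate-Sen constant may be taken to be $c_1=1$, by Tate's almost \'etale theorem.

The group $G_{E_r}$ acts trivially on $M/p^8M$, and $8>c_1+2c_2+2c_3$. The descent in \cite[\S3.2, Prop.~3.2.6]{BC} therefore gives a basis of $M\otimes\cO_{\C_p}$, fixed by $G_{E_\infty}$, in which $\gamma$ has a matrix $U\equiv1\bmod p^2$ with entries in $\cO_{E_r}$. In this basis $\Theta=\log U/\log\chi(\gamma)$, where $\chi$ is the cyclotomic character. Since $v_p(\log\chi(\gamma))=r$, we may take $k=2r$.
\end{proof}

\subsection{Proof of Theorem \ref{discthm}}

By (\ref{discm}) it suffices to prove
\begin{equation}\label{mbound}
\log m(s)\ll\theta(s)+\log d(s).
\end{equation}
Apply Lemma \ref{senlem} to $\V_s\otimes\Z_p$ over the completion of $\iota K(s)$. The hypothesis on weights is exactly the maximality of $s$. For \emph{every} $\iota$ above $p$ we get
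\[ v_p(m(s))\log p\ll\log p+\delta_\iota(s). \]
Since $\delta_\iota(s)\leq\log p+\log d(s)$, the primes dividing $N$ contribute $O(1+\log d(s))$ to $\log m(s)$.

Now suppose that $p\mid m(s)$ and $p\nmid N$. Let $\ell_\iota(s)$ be the local height of $\iota s$ relative to the boundary of $\overline{\mathcal S}$. If $K(s)$ is ramified at $\iota$, then $\delta_\iota(s)\geq\frac12\log p$. If it is unramified, the representation is not crystalline, by Lemma \ref{senlem}(2). Then $\iota s$ meets the boundary, and $\ell_\iota(s)\geq\log p$. In both cases
\[ v_p(m(s))\log p\ll\delta_\iota(s)+\ell_\iota(s). \]
Average over $\iota$ and sum over $p$. These primes contribute $O(\Delta(s)+\theta(s))$, and Proposition \ref{ramprop} gives (\ref{mbound}). \qed

\subsection{De Rham Heights}

\begin{prop}\label{dRprop}
Fix a frame of $\mathcal V$ over $S$. For $s$ maximal, the matrix of $e_s$ in this frame has height $\ll\theta(s)+\log d(s)$.
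\end{prop}

\begin{proof}
By Minkowski's theorem, $\Lambda_s$ contains $b$ independent vectors $\lambda_i$ with $|\langle\lambda_i,\lambda_i\rangle|\ll|\disc\Lambda_s|$. The projector $e_s$ is a fixed rational function of their de Rham coordinates and of the matrix of the cup product. By Theorem \ref{discthm}, it suffices to show that for a fixed section $\omega$ of $\mathcal V$ and any non-zero $\lambda\in\Lambda_s$,
\[ \hgt\langle\omega_s,\lambda\rangle\ll\theta(s)+\log|\langle\lambda,\lambda\rangle|. \]

At an infinite place, $\lambda$ has Hodge norm $|\langle\lambda,\lambda\rangle|^{1/2}$. The Hodge norm of $\omega$ grows at most polynomially at the boundary \cite{Schmid}. So the infinite places contribute an acceptable amount.

For the finite places, extend $g$ to a projective morphism $\mathcal X\to\mathcal S'$, where $\mathcal S'$ is a regular projective model of $\overline S$ over $\cO_K$. The second hyperdirect image $\mathcal H$ of $\Omega^\bullet_{\mathcal X/\mathcal S'}$ is coherent. Thus $\omega$ extends to a section of $\mathcal H(B)$, for some effective divisor $B$ disjoint from $S$. Let $\beta$ be a local equation of $B$ at the reduction of $\iota s$. Over the valuation ring $\cO$ of a large enough finite extension of $\Q_p$, the class $\beta(s)\omega_s$ comes from $H^2(\mathcal X_s,\Omega^\bullet_{\mathcal X_s/\cO})$.

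Let $Z\subset X_s$ be a geometrically irreducible curve, and let $\mathcal Z\to\mathcal X_s$ be a regular proper model of its normalization. Pull our class back to the complex $[\cO_{\mathcal Z}\to\Omega^1_{\mathcal Z/\cO}]$. Since $H^2(\mathcal Z,\cO_{\mathcal Z})=0$, it comes from $H^1(\Omega^1_{\mathcal Z/\cO})$. Its trace lies in $\cO$, because $\Omega^1_{\mathcal Z/\cO}$ maps canonically to the dualizing sheaf \cite[\S6.4]{Liu}.

Now $\lambda$ is an integral combination of classes of such curves. Hence $|\iota\langle\omega_s,\lambda\rangle|\leq|\beta(\iota s)|^{-1}$, and the finite places contribute $O(\theta(s))$.
\end{proof}

\section{Application to Finiteness}

From now on $g$ has full monodromy, $a\geq1$ and $b\geq a+2$. In particular $n\geq5$.

\subsection{Preliminaries}

\subsubsection{Power Series}

Put $\varepsilon_p=(\log p)/p$ and $\varepsilon_\infty=1$. The following is a relaxed form of the adelic power series of \cite{Urbanik}.

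\begin{defn}
A power series $\sum_J f_Jt^J$ in finitely many variables over a number field is \emph{moderate} if, for some $C$, we have $\log|\iota f_J|\leq C\varepsilon_p(|J|+1)$ for all $\iota$ and $J$.
\end{defn}

\begin{lem}\label{modlem}
Moderate series form a ring. They are stable under:
\begin{itemize}
\item[-] substitution of moderate series without constant term;
\item[-] multiplicative and compositional inversion, when these exist;
\item[-] extraction of roots of series with constant term $1$; and
\item[-] exact division by a linear form.
\end{itemize}
Given finitely many moderate series in $(t,w)$, there is a constant $C$ with the following property. If $\max(|t|,|w|)\leq e^{-C\varepsilon_p}$, then their images under $\iota$ converge at $(t,w)$, and those lying in the ideal $(t,w)^T$, with $T\geq1$, have absolute value at most $\max(|t|,|w|)^{T/2}$.
\end{lem}

\begin{proof}
At any finite set of places, moderateness only asks for a positive radius of convergence. At the other places we may assume that the finitely many non-zero constants involved are units. There the condition says, after changing $C$, that $f(\varpi t)$ is integral whenever $|\varpi|\leq e^{-C\varepsilon_p}$. Both conditions are preserved by the listed operations, again after changing $C$. For compositional inversion, use $f(\varpi t)/\varpi$. The last assertion follows by estimating term by term.
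\end{proof}

Algebraic power series are moderate, by Eisenstein's theorem. So are the solutions over a number field of a linear differential system at an ordinary point, when the coefficients of the system are algebraic functions. Indeed, they have positive radius at every place, and for almost all $p$ their $j$-th coefficient is bounded by $|j!|_p^{-1}\leq p^{j/(p-1)}$.

\subsubsection{Orthogonal Projectors}

Fix a split quadratic space $V$ of dimension $n$ over $\Q$, and an isotropic subspace $F$ of dimension $a$. Put $G=\SO(V)$. Let $\mathcal E$ be the variety of orthogonal projectors of rank $2a$. Over $\C$ it is homogeneous under conjugation by $G$. For $e\in\mathcal E$ put $Q_e(v,v')=\langle ev,v'\rangle$. Let $R_F$ be the unipotent radical of the stabilizer of $F$.

\begin{lem}\label{linlem}
Let $e\in\mathcal E$ satisfy $F\subset\im e$.
\begin{itemize}
\item[(1)] The form $Q_e$ vanishes on $F^\perp$.
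\item[(2)] If $v\notin F^\perp$, then $Q_{heh^{-1}}(v,v)\neq0$ for some $h\in R_F$. If $0\neq v\in F^\perp$, then $heh^{-1}v\neq0$ for some $h\in R_F$.
\item[(3)] For any subspace $U\subset V_\C$ of dimension at least $2$, the locus $\mathcal W_U=\{e'\in\mathcal E:Q_{e'}|_U=0\}$ has codimension at least $2$.
\end{itemize}
\end{lem}

\begin{proof}
We have $F^\perp=F\oplus\ker e$, so $e(F^\perp)=F$. This gives (1).

As $h$ runs over $R_F$, the kernel of $heh^{-1}$ runs over the graphs of all linear maps $\phi:\ker e\to F$. For an orthonormal basis $(\lambda_i)$ of $\ker e$ we have
\[ Q_{heh^{-1}}(v,v)=\langle v,v\rangle-\sum_i\langle v,\lambda_i+\phi\lambda_i\rangle^2. \]
If $v\notin F^\perp$, this is a non-constant function of $\phi$. Also, no non-zero vector lies on all the graphs. This gives (2).

For (3), suppose that $\mathcal W_U$ contains an irreducible divisor $\mathcal D$, and let $0\neq v\in U$. The locus $Q_{e'}(v,v)=0$ is a proper subset of $\mathcal E$, by (2) applied to a translate of $F$. So $\mathcal D$ is one of its components, and is stable under the identity component $G_v$ of the stabilizer of the line $\C v$.

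The group $G_v$ is either $\SO(v^\perp)$ or a maximal parabolic subgroup. As $n\geq5$, it is a maximal connected subgroup of $G$, and it determines the line $\C v$. Two independent vectors of $U$ therefore make $\mathcal D$ stable under $G$. This contradicts homogeneity.
\end{proof}

\subsubsection{Functional Transcendence}

We use the Ax-Schanuel theorem in the following form \cite[Thm.~1.1]{BT}; see also \cite{BCFN}.

\begin{thm}\label{AS}
Consider a polarizable integral variation of Hodge structure on a smooth connected complex variety $B$. Let $\Sigma$ be a flat leaf in the frame bundle of the associated algebraic vector bundle, and let $\Omega$ be its Zariski closure. Let $Z\subset\Omega$ be an algebraic subvariety. If a component of $Z\cap\Sigma$ has dimension greater than $\dim B-\operatorname{codim}_\Omega Z$, then its image in $B$ is not Zariski dense.
\end{thm}

\subsection{Proof of Theorem \ref{heightthm}}

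Suppose the theorem is false. Then there are distinct maximal points $s_i$ with
\begin{equation}\label{contra}
\theta(s_i)/(1+\log d(s_i))\longrightarrow\infty.
\end{equation}

\paragraph{Preliminary Reductions:} After passing to a finite cover and shrinking $S$, we identify $(\mathcal V,\langle\cdot,\cdot\rangle,F^2)$ with the constant triple $(V,\langle\cdot,\cdot\rangle,F)\otimes\cO_S$. Then $F^1$ is identified with $F^\perp$.

The points $z_i=(s_i,e_{s_i})$ lie in $S\times\{e\in\mathcal E:F\subset\im e\}$. Passing to a subsequence, we assume that their Zariski closure $Y$ is geometrically irreducible, and that every proper closed subset of $Y$ contains only finitely many $z_i$. The variety $Y$ dominates $S$. By Noether normalization, after shrinking $S$ there is a finite surjective map
\[ \pi=(\mathrm{pr}_S,u_1,\dots,u_r):Y\to S\times\mathbb{A}^r,\qquad r\geq0. \]

Only now do we choose the centre. Let $s_0$ be any maximal point remaining in $S$, and remove it from the sequence. Enlarge $K$ so that it is Galois over $\Q$, and so that $Y$, $\pi$, $s_0$ and the de Rham classes of $\Lambda_{s_0}$ are defined over it. Let $x\in\cO(S)$ be a local parameter at $s_0$. We may take $\theta$ to be attached to the divisor $s_0$. By Proposition \ref{dRprop} and (\ref{contra}), there is a constant $C_0$ with
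\begin{equation}\label{C0}
\hgt x(s_i)+\hgt u(z_i)\leq C_0\,\theta(s_i).
\end{equation}

\paragraph{$G$-function Setup:} Let $\Pi(x)\in G(K[[x]])$ be parallel transport from $s_0$ to the point with parameter $x$. Its entries are moderate. By full monodromy, its graph is Zariski dense in $S\times G$.

A basis of $\Lambda_{s_0}$ gives an injection $j:K^b\to V_K$. Consider
\[ U(x)=\{v:\Pi(x)jv\in F^\perp\}, \]
which is the kernel of an $a\times b$ matrix. This matrix has rank $a$ exactly when $\Pi(x)^{-1}F\cap\im e_{s_0}=0$. Since $a\leq b$, a general translate of $F$ meets $\im e_{s_0}$ trivially, by Kleiman's transversality theorem \cite{Kleiman} on the quadric of isotropic lines. So the matrix has rank $a$ over $K((x))$.

Choose an $a\times a$ minor of least $x$-adic order. Cramer's rule gives a $b\times(b-a)$ matrix $\kappa$ of moderate series whose columns span $U(x)$, and which has the identity matrix in $b-a$ fixed rows.

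The matrix $\kappa$ is not constant, since no non-zero flat section stays in $F^\perp$. Write one non-constant entry as $\alpha+\beta t^\nu$, where $\beta\neq0$ and $t=x+O(x^2)\in K[[x]]$. By Lemma \ref{modlem}, the change of parameter from $x$ to $t$ is moderate in both directions. From now on we express everything in terms of $t$, and write $s(t)$ for the point with parameter $t$.

For $\sigma\in\Gal(K/\Q)$, let $\kappa^\sigma(w)$ be the series with conjugated coefficients, in a new variable $w$. Call a germ of irreducible analytic curve through the origin of the $(t,w)$-plane \emph{trivial} for $\sigma$ if $\kappa^\sigma(w)=\kappa(t)$ on it. On such a germ $\sigma(\beta)w^\nu=\beta t^\nu$. So there are finitely many trivial germs, and each is a line $w=\zeta t$ with $\zeta\in\Qb$.

\paragraph{Places of Proximity:} Let $\ell_\iota(s)\geq0$ be local heights for the divisor $s_0$, given by a model for almost all $p$. Say that $\iota$ is \emph{close} for $s$ if $\ell_\iota(s)\geq C\varepsilon_p$. We will enlarge the constant $C$ finitely many times, always independently of $s$.

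For $C$ large and $\iota$ close, $\iota s$ has a parameter $t_\iota\in\Qb_p$. The difference $\ell_\iota(s)-\log|t_\iota|^{-1}$ is bounded, and it vanishes for almost all $p$. Moreover Lemma \ref{modlem} and Proposition \ref{realprop}(3) apply.

For almost all $p$, a positive value of $\ell_\iota(s)$ is at least $(\log p)/d(s)$. If such an $\iota$ is not close, then $p\leq Cd(s)$. Since $\sum_{p\leq y}\varepsilon_p=\log y+O(1)$, we obtain
\begin{equation}\label{prox}
\av_{\iota\text{ close}}\log|t_\iota|^{-1}\geq\theta(s)-O_C(1+\log d(s)).
\end{equation}

\paragraph{Relations:} Define matrices, linear in $e$ and with moderate coefficients, by
\begin{align*}
f_0(t,e)&=e\,\Pi(t)j\kappa(t),\\
f_\sigma(t,w,e)&=\text{the Gram matrix of the columns of }\Pi(t)j\kappa^\sigma(w)\text{ under }Q_e.
\end{align*}
When a series is evaluated at a place, $\iota$ is understood to be applied to its coefficients.

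\begin{lem}\label{rellem}
Let $s$ be maximal and let $\iota$ be close. Then one of the following holds.
\begin{itemize}
\item[(1)] $f_0(t_\iota,\iota e_s)=0$.
\item[(2)] There are $\sigma$ and $w_\iota$, with $|w_\iota|=|t_\iota|$, such that $\kappa^\sigma(w_\iota)\neq\kappa(t_\iota)$ and $f_\sigma(t_\iota,w_\iota,\iota e_s)=0$.
\end{itemize}
\end{lem}

\begin{proof}
We use the $\Q_p$-subspace $\mathcal R_{s,\iota}\subset V\otimes\Qb_p$ of Proposition \ref{realprop}. It contains both $\Lambda_s$ and $\Pi(t_\iota)j(\Q_p^b)$, and the cup product on it takes values in $\Q_p$.

Suppose first that $\kappa(t_\iota)$ has entries in $\Q_p$. Then the columns of $\Pi(t_\iota)j\kappa(t_\iota)$ lie in $\mathcal R_{s,\iota}\cap F^\perp$. By Proposition \ref{realprop}(2) they are killed by $e_s$. This is case (1).

Otherwise choose $\tau\in\Gal(\Qb_p/\Q_p)$ that moves $\kappa(t_\iota)$. Write $\tau\iota=\iota\sigma$ on $K$, and put $w_\iota=\tau(t_\iota)$. By continuity, $\tau(\kappa(t_\iota))=\kappa^\sigma(w_\iota)$. Consider the form
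\[ q(v,v')=Q_{\iota e_s}\big(\Pi(t_\iota)jv,\Pi(t_\iota)jv'\big). \]
The operator $1-e_s$ is the orthogonal projection onto the span of $\Lambda_s$, so it preserves $\mathcal R_{s,\iota}$. Hence $q$ has coefficients in $\Q_p$. By Lemma \ref{linlem}(1), $q$ vanishes on the column span of $\kappa(t_\iota)$. Applying $\tau$, it vanishes on that of $\kappa^\sigma(w_\iota)$. This is case (2).
\end{proof}

\paragraph{Non-Triviality:} The relations involve the extra variable $w$. We must therefore show that they impose \emph{two} conditions on $Y$.

\begin{prop}\label{pairprop}
There are finitely many pairs $(H_1,H_2)$ of non-zero polynomials in $u_1,\dots,u_r$, with moderate coefficients in $(t,w)$, such that:
\begin{itemize}
\item[(1)] $H_1$ and $H_2$ are coprime in $\C\{t,w\}[u]$; and
\item[(2)] for each $i$ and each $\iota$ close for $s_i$, one of the pairs vanishes at $(t_\iota,w_\iota,\iota u(z_i))$, for some $w_\iota$ with $|w_\iota|\leq|t_\iota|$.
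\end{itemize}
\end{prop}

\begin{proof}
Let $f$ be one of $f_0$, $f_\sigma$. Let $f_c$ be a linear combination of its entries, with rational coefficient vector $c$. Take the norm along $\pi$, and expand the elements of $\cO(S)$ in $t$. This gives a polynomial $\mathcal N(f_c)$ in $u$ with moderate coefficients.

Since $S\times\mathbb{A}^r$ is normal, the value of $\mathcal N(f_c)$ is the product, with positive multiplicities, of the values of $f_c$ on the fibre of $\pi$. The polynomials $\mathcal N(f_c)$ depend polynomially on $c$. They all vanish at $(t,w,u)$ exactly when $f$ has a zero in $\pi^{-1}(s(t),u)$.

\medskip\noindent\emph{Step 1: some $\mathcal N(f_{0,c})$ is non-zero.} Otherwise, on some open disc there is a branch $(s(t),e(t))$ of the curve $\pi^{-1}(S\times\{0\})$ on which $f_0$ vanishes. Thus, for $\gamma=\Pi(t)$, the projector $e(t)$ kills $\gamma j(\C^b)\cap F^\perp$.

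This is a Zariski closed condition on the open set of $\gamma\in G$ where the intersection has dimension $b-a$. The monodromy remains Zariski dense on a finite cover of $S$, so the condition holds on this entire open set. Taking $\gamma=h^{-1}\Pi(t)$ with $h\in R_F$ contradicts Lemma \ref{linlem}(2).

The pair $(\mathcal N(f_{0,c}),w)$, with $w_\iota=0$, now accounts for case (1) of Lemma \ref{rellem}.

\medskip
Next fix $\sigma$. Let $\phi\in\C\{t,w\}[u]$ be an irreducible element dividing every $\mathcal N(f_{\sigma,c})$. We claim that $\phi$ defines either the line $t=0$ or a trivial line. Let $U'(w)$ be the column span of $\kappa^\sigma(w)$, which has dimension $b-a\geq2$. The equation $f_\sigma=0$ says that
\begin{equation}\label{Wrel}
\Pi(t)^{-1}e\,\Pi(t)\in\mathcal W_{jU'(w)}.
\end{equation}

\medskip\noindent\emph{Step 2: $\phi$ does not involve $u$.} Suppose it does. Fix a general small $w$, and put $\mathcal W=\mathcal W_{jU'(w)}$. For general small $t$, the intersection $Y_{s(t)}\cap\Pi(t)\mathcal W\Pi(t)^{-1}$ is then non-empty of dimension at least $r-1$.

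On the other hand $\dim Y_s=r$. By Lemma \ref{linlem}(3) and Kleiman's theorem, the constructible set of $(s,\gamma)$ for which $Y_s\cap\gamma\mathcal W\gamma^{-1}$ is this large is not dense in $S\times G$. This contradicts the density of the graph of $\Pi$.

\medskip\noindent\emph{Step 3: reduction to an algebraic curve.} So $\phi$ defines a curve germ $\Gamma$, which we may assume is not $t=0$. On an open piece of $\Gamma$, the coordinate $w$ is a holomorphic function of $t$, and (\ref{Wrel}) holds for a branch $e=e(t)$ of $\pi^{-1}(S\times\{0\})$.

The variable $w$ is a local parameter on the conjugate curve $S^\sigma$. The conjugate family also has full monodromy, and its parallel transport is $\Pi^\sigma(w)$. For $\gamma'\in G$ put
\[ U'_{\gamma'}=\{v:\gamma'j^\sigma v\in F^\perp\}. \]
Let $G^\circ\subset G$ be the open set where this space has dimension $b-a$. If $w\neq0$ is small, then $\Pi^\sigma(w)\in G^\circ$ and $U'(w)=U'_{\Pi^\sigma(w)}$.

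The function $w$ is not identically zero on $\Gamma$. Otherwise (\ref{Wrel}) and the density of the monodromy would put a whole $G$-orbit inside the proper subset $\mathcal W_{jU'(0)}$. Shrinking our piece of $\Gamma$, we assume that $t$ and $w$ do not vanish on it.

Let $Z\subset S\times S^\sigma\times G\times G^\circ$ be the set of $(s,s',\gamma,\gamma')$ such that
\begin{equation}\label{Zrel}
\gamma^{-1}e\gamma\in\mathcal W_{jU'_{\gamma'}}
\end{equation}
for some $(s,e)\in\pi^{-1}(s,0)$. By Lemma \ref{linlem}(3), $Z$ has codimension at least $2$. The graph of $(\Pi,\Pi^\sigma)$ lies in a two-dimensional leaf that is Zariski dense in $S\times S^\sigma\times G\times G$. This leaf meets $Z$ in a set containing the lift of our piece of $\Gamma$. By Theorem \ref{AS}, the image of $\Gamma$ in $S\times S^\sigma$ lies on an algebraic curve.

\medskip\noindent\emph{Step 4: $\Gamma$ is trivial.} Let $B$ be a smooth connected cover of that curve on which $e(t)$ is single-valued. Fix a general point $(t,w)$ of our piece of $\Gamma$. Let $G'\subset G\times G$ be the connected algebraic monodromy group of $\V\oplus\V^\sigma$ on $B$, based at this point.

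The closed condition (\ref{Zrel}) persists on the Zariski closure of the leaf over $B$. So it holds for $e=e(t)$ and
\[ (\gamma,\gamma')=(h\Pi(t),h'\Pi^\sigma(w)),\qquad (h,h')\in G', \]
whenever $\gamma'\in G^\circ$.

Since $B$ dominates $S$, the first projection $\operatorname{Lie}G'\to\operatorname{Lie}G$ is surjective. It is a morphism of Hodge structures, because connected monodromy groups are normalized by the Mumford-Tate group \cite{AndreMT}. It is therefore surjective on $F^0$, the subalgebra preserving the Hodge filtration. Hence every $h\in R_F$ lifts to some $(h,h')\in G'$ with $h'F=F$.

Such an $h'$ does not change $U'_{\gamma'}$. So $Q_{h^{-1}e(t)h}$ vanishes on $\Pi(t)jU'(w)$ for all $h\in R_F$. By Lemma \ref{linlem}(2), $\Pi(t)jU'(w)\subset F^\perp$. That is, $U'(w)=U(t)$, and so $\kappa^\sigma(w)=\kappa(t)$. This proves the claim.

\medskip\noindent\emph{Step 5: conclusion.} By the claim, some $\mathcal N(f_{\sigma,c_1})$ is non-zero. Consider its irreducible factors other than $t$ and the trivial lines. Each divides $\mathcal N(f_{\sigma,c})$ only for $c$ in a proper Zariski closed set. Choose $c_2$ outside these finitely many sets.

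Divide $\mathcal N(f_{\sigma,c_1})$ and $\mathcal N(f_{\sigma,c_2})$ by the largest possible powers of $t$ and of the trivial linear forms $w-\zeta t$. The quotients $H_1,H_2$ are coprime and have moderate coefficients. In case (2) of Lemma \ref{rellem}, both norms vanish at $(t_\iota,w_\iota,\iota u(z_i))$. The removed factors do not vanish there, because $t_\iota\neq0$ and $\kappa^\sigma(w_\iota)\neq\kappa(t_\iota)$. So $H_1$ and $H_2$ vanish there.
\end{proof}

\paragraph{The Auxiliary Polynomial:} We now eliminate $w$.

\begin{lem}\label{auxlem}
Let $A\geq1$ be an integer. There are $D\geq1$ and a non-zero $P\in\Qb[x,u]$, of degree at most $D$ in $x$ and total degree at most $D$ in $u$, with the following property. For each pair $(H_1,H_2)$ of Proposition \ref{pairprop},
\[ P(x(t),u)=B_1H_1+B_2H_2+R, \]
where $B_1,B_2\in\Qb[t,w,u]$, and $R$ is a polynomial of degree at most $D$ in $u$ whose coefficients are moderate and lie in $(t,w)^{AD}$.
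\end{lem}

\begin{proof}
Homogenize $H_1$ and $H_2$ using a new variable $u_0$. They remain coprime, so they generate an ideal $I$ of height at least $2$. Hence $\Qb[[t,w,u_0,\dots,u_r]]/I$ has dimension at most $r+1$. Its quotient by the $M$-th power of $(t,w,u_0,\dots,u_r)$ therefore has length $O(M^{r+1})$.

This quotient is graded by the degree in $(u_0,\dots,u_r)$. Its piece of degree $D$ is
\[ \mathcal Q_D=\Qb[[t,w]][u_0,\dots,u_r]_D\big/\big(I_D+(t,w)^{M-D}\big). \]
Take $M=(2A+2)D_0$. For some $D\in[D_0,2D_0]$, the sum of $\dim\mathcal Q_D$ over all the pairs is $O_A(D_0^{\,r})$. We also have $M-D\geq AD$.

The polynomial $P$ has at least $D_0^{\,r+1}/r!$ coefficients. For $D_0$ large, we can thus choose $P\neq0$ whose homogenization to degree $D$ maps to zero in every $\mathcal Q_D$. Truncate the homogeneous cofactors modulo $(t,w)^{AD}$, and set $u_0=1$.
\end{proof}

\paragraph{Conclusion:} Fix $A>2C_0$, and take $P$ and $D$ from Lemma \ref{auxlem}. Enlarge $C$ one last time, so that Lemma \ref{modlem} applies to the coefficients of the remainders $R$.

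The map $(x,u):Y\to\mathbb{A}^{r+1}$ is dominant. So $\xi_i=P(x(s_i),u(z_i))$ is a non-zero algebraic number for all large $i$. If $\iota$ is close, Proposition \ref{pairprop} gives $\iota\xi_i=R(t_\iota,w_\iota,\iota u(z_i))$ for one of the remainders. Therefore
\[ \log|\iota\xi_i|\leq-\tfrac12AD\log|t_\iota|^{-1}+D\log^+\|\iota u(z_i)\|+c_p. \]
At every other $\iota$ we have the trivial bound
\[ \log|\iota\xi_i|\leq D\log^+|\iota x(s_i)|+D\log^+\|\iota u(z_i)\|+c_p. \]
The constants $c_p$ are independent of $i$ and vanish for almost all $p$. The product formula, together with (\ref{C0}) and (\ref{prox}), gives
\[ 0\leq D\big(C_0-\tfrac12A\big)\,\theta(s_i)+O(1+\log d(s_i)). \]
This contradicts (\ref{contra}). \qed

\subsection{Proof of Theorem \ref{mainthm}}

\paragraph{Number Fields:} Suppose first that $g$ is defined over a number field $K$. The divisor classes on a geometric generic fibre have finite monodromy, so all maximal points are algebraic.

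Let $s$ be maximal, and put $d=d(s)$. Theorem \ref{heightthm} and (\ref{mbound}) give $m(s')\leq(2d)^{O(1)}$ for every $K$-conjugate $s'$ of $s$. The height bound also shows that at least half of these conjugates lie at distance at least $(2d)^{-O(1)}$ from the boundary of $\overline S(\C)$.

Cover $S(\C)$ by finitely many discs and sectors, and trivialize $\V$ on each. For a point $y$ of one of them, let $e(y)$ be the real matrix of the projector onto $H^{2,0}\oplus H^{0,2}$. The map $y\mapsto e(y)$ is definable in $\mathbb{R}_{\mathrm{an},\exp}$ \cite{BKT}. Let $\Xi$ be its image.

For a fixed projector $e$, the isotropic $a$-planes contained in $\im e$ have codimension $ab\geq3$ among all isotropic $a$-planes. If $e$ moves along an algebraic curve, they still sweep out a subset that is not Zariski dense. By full monodromy, $H^{2,0}_y$ lies in such a subset for only countably many $y$.

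It follows that $\Xi$ contains no semialgebraic arc. It also follows that the fibres of $y\mapsto e(y)$ are countable, and hence of bounded finite size by o-minimality. By the Pila-Wilkie theorem \cite{PW}, $\Xi$ contains $O_\epsilon(T^\epsilon)$ rational points of height at most $T$.

For a conjugate $s'$, the matrix $e(s')=e_{s'}$ is rational with denominator $m(s')$. It has operator norm $1$ for the Hodge metric, and this metric has at most polynomial distortion at the boundary \cite{Schmid}. We thus obtain $\gg d$ rational points of $\Xi$ of height at most $(2d)^{O(1)}$. So $d$ is bounded. By Theorem \ref{heightthm} the height is bounded too, and Northcott's theorem gives finiteness.

\paragraph{The General Case:} Spread $g$ out to a family over a smooth relative curve $\mathcal T\to B$ defined over $\Qb$, with $B$ smooth and connected. Then $S$ is the fibre over a complex point lying above the generic point of $B$. Shrinking $B$, we assume that $\mathcal T\to B$ is a topological fibration. The variable parts of the fibres then form a variation $\V$ on $\mathcal T$. After a finite cover, its period map $\varphi$ takes values in a quotient by a torsion-free arithmetic group. Any fibre $S'$ over a point of $B(\Qb)$ satisfies our hypotheses, so it has finitely many maximal points.

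Suppose that $S$ has infinitely many. The $\Qb$-Zariski closure of each is a divisor in $\mathcal T$, along which the divisor classes spread out. There, Griffiths transversality gives $\nabla F^2\subset(F^1\cap\Lambda^\perp)\otimes\Omega^1=F^2\otimes\Omega^1$. So $\varphi$ is constant on infinitely many divisors. Their union is Zariski dense and the Kodaira-Spencer map is algebraic, so $\varphi$ has rank one.

Period maps extend to proper maps on partial compactifications \cite[\S9]{Griffiths}. So the closure of $\varphi(\mathcal T)$ is an irreducible analytic curve. After adding finitely many points, both $S$ and $S'$ map onto it with finite fibres. Maximality depends only on the period point, so $S'$ has infinitely many maximal points. This is a contradiction. \qed

\appendix

\section{Real and $p$-adic Structures}

This appendix collects the comparison results used in Lemma \ref{rellem}. Let $s\in S(\Qb)$. For $p=\infty$, let $\mathcal R_{s,\iota}\subset\mathcal V_s\otimes_\iota\C$ be the real Betti realization of the variable part of $H^2(1)$. For $p<\infty$, let $V_p$ be the $p$-adic realization, and put
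\[ \mathcal R_{s,\iota}=\bigcup_E\,\big(V_p\otimes B_{\mathrm{cris}}^{\varphi=1}\big)^{G_E}\ \subset\ \mathcal V_s\otimes_\iota\Qb_p. \]
Here $E$ runs over the finite extensions of $\Q_p$ containing $\iota K(s)$. The inclusion comes from the de Rham comparison isomorphism. This isomorphism exists in families \cite{Scholze} and is compatible with cup products and divisor classes (see \cite{BS}).

\begin{prop}\label{realprop}
~
\begin{itemize}
\item[(1)] The $\Q_p$-space $\mathcal R_{s,\iota}$ contains $\Lambda_s$, and the cup product on it takes values in $\Q_p$.
\item[(2)] If $s$ is maximal, then $e_s$ kills $\mathcal R_{s,\iota}\cap F^1$.
\item[(3)] Fix $s_0\in S(K)$. For each embedding of $K$ there is a disc around $s_0$ such that parallel transport carries $\mathcal R_{s_0,\iota}$ onto $\mathcal R_{s,\iota}$ whenever $\iota s$ lies in the disc. For almost all $p$ one may take the full residue disc.
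\end{itemize}
\end{prop}

\begin{proof}
For $p=\infty$, parts (1) and (3) are clear. Part (2) holds because a real class in $F^1$ has type $(1,1)$.

Let $p<\infty$. Divisor classes are fixed by some $G_E$, and $(B_{\mathrm{cris}}^{\varphi=1})^{G_E}=\Q_p$. This gives (1).

After the Tate twist, $F^1$ becomes $\operatorname{Fil}^0$. Since $B_{\mathrm{cris}}^{\varphi=1}\cap B_{\mathrm{dR}}^+=\Q_p$, an element of $\mathcal R_{s,\iota}\cap F^1$ lies in $V_p^{G_E}$ for some $E$. The representation $e_sV_p$ has no Hodge-Tate weight $0$, so it has no such invariants. This gives (2).

For (3), suppose first that the family has good reduction over the residue disc of $s_0$, as it does for almost all $p$. By the crystalline comparison theorem, both spaces consist of the Frobenius-fixed vectors in the variable part of $H^2_{\mathrm{cris}}(1)\otimes\Q_p^{\mathrm{nr}}$ of the common special fibre. The two Berthelot-Ogus identifications with de Rham cohomology differ by parallel transport \cite{BO}. This proves (3) at these primes.

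At the remaining primes we use Shimizu's $p$-adic monodromy theorem \cite{Shimizu}. It states that a de Rham $\Z_p$-local system on a smooth rigid variety becomes horizontal semistable \'etale locally around each classical point. After a finite extension of scalars, this holds on a small disc around $s_0$.

Horizontal semistability provides a single $(\varphi,N)$-module $D^\nabla_{\mathrm{st}}$ that spans the flat sections on the disc. By functoriality of the period rings, evaluation at any classical point identifies it with $D_{\mathrm{st}}$ of the fibre, compatibly with evaluation of flat sections. At every such point, $\mathcal R_{s,\iota}$ is therefore the value of the fixed space of flat sections $(D^\nabla_{\mathrm{st}}\otimes\Q_p^{\mathrm{nr}})^{\varphi=1,N=0}$.
\end{proof}

\end{document}
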